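# The spin autocorrelation of the spin 1/2 Heisenberg chain at $T=\infty$ decays with exponent 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the single-site spin autocorrelation of the isotropic spin 1/2 chain at infinite temperature is $O(t^{-2/3+\varepsilon})$ for every $\varepsilon>0$, without time averaging. The same bound holds, uniformly in the separation, for every local operator with no singlet part. A matching lower bound holds for the time average. The decay exponent is therefore exactly $2/3$, and is neither the diffusive value $1/2$ nor the value $.705$ obtained from exact diagonalization. The proof uses exact creation operators for Bethe strings to turn dephasing by thermal quasiparticles into an identity.

## 1. Introduction

The theory of spin diffusion of Bloembergen and de Gennes [1] predicts that in one dimension the autocorrelation of a conserved spin decays at high temperature as $t^{-1/2}$. The standard test of this prediction is the chain

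$$H=\tfrac12\sum_x\left(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}+\Delta\,\sigma^3_x\sigma^3_{x+1}\right).\tag{1.1}$$

Let $\langle\cdot\rangle$ be the normalized trace on the infinite chain, let $X(t)=\alpha_t(X)=e^{itH}Xe^{-itH}$, and put

$$C(x,t)=\langle\sigma^3_0(t)\sigma^3_x\rangle,\qquad S^z(t)=C(0,t).\tag{1.2}$$

Fabricius and McCoy [2] fitted $S^z(t)$, on 16 sites and for $t\le6$, to a power law with a damped oscillation. At $\Delta=1$ they found the exponent $.705$. Later simulations [3] and the kinetic theory of long strings [4] point to $2/3$. The following rigorous results bear on the question.

1) At $\Delta=0$, $S^z(t)=J_0(2t)^2$ [5].

2) At commensurate anisotropies with $|\Delta|<1$ the spin Drude weight is positive [6].

3) At $\Delta=1$, Takasan [7] has shown that $\sum_xx^2C(x,t)=t^{4/3+o(1)}$. He also cites derivations of this exponent in public manuscripts and in independent work of Cao, Yu and Li. We know these only through his paper.

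The third result does not give the decay of $S^z(t)$. The second moment tests only the longest wavelengths, whereas $S^z(t)$ is an integral over all wave numbers. Moreover $C(x,t)$ is not known to be positive, and even a positive function with this second moment could have a narrow, slowly decaying peak at $x=0$. In this paper we exclude any such peak.

**Theorem.** *Let $\Delta=1$ and $\varepsilon>0$.*

*(a) Let $A$ and $B$ be local operators, and suppose that the average of $A$ over global spin rotations vanishes. Let $B_x$ be the translate of $B$ by $x$. Then, for all $t\ge1$,*

$$\sup_x|\langle A(t)B_x\rangle|\le K(A,B,\varepsilon)\,t^{-2/3+\varepsilon}.\tag{1.3}$$

*(b) For all large $t$,*

$$\frac2t\int_0^t\Big(1-\frac st\Big)S^z(s)\,ds\ge t^{-2/3-\varepsilon}.\tag{1.4}$$

*In particular $\limsup_{t\to\infty}\ln|S^z(t)|/\ln t=-2/3$.*

The new result is (a). It rests on the fact that a string which passes a local operator conjugates it by a pair of transfer matrices. In sec. 2 we construct these conjugations, and in sec. 3 we show that averaging over them makes any nonsinglet operator small. In sec. 4 we bound fluxes and obtain (b). In sec. 5 we construct the string creation operators. In sec. 6 we show that the averaging may be inserted into the correlation function at almost no cost, which gives (a).

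Several ingredients are due to others. Averaging over transfer matrices of many sizes, and its use to bound currents in mean square, are in [7]. Part (b) is obtained by that method, which we develop here in all $L^p$ norms. The quasilocality in Lemma 1 goes back to [8]. Equation (5.8) is a local operator form of the string–charge duality of [9]. Our creation operators are nonlocal currents in the spirit of [10], and the picture of dephasing by passing particles is that of [4,11].

## 2. Auxiliary spin lines

From now on $H=\sum_xP_{x,x+1}$, with $P$ the exchange operator. This is (1.1) at $\Delta=1$ up to a constant.

### Conventions

Let $\mathcal M$ be the von Neumann algebra of the chain in the trace state, $\mathcal M_I$ the algebra of the sites in $I$, and $E_I$ the conditional expectation onto it. Auxiliary matrix algebras also carry the normalized trace, and $E_{\rm a}$ traces them out. We write $\|X\|_p=\langle|X|^p\rangle^{1/p}$, with $2\le p<\infty$ unless stated otherwise. Martingale differences satisfy [12]

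$$\Big\|\sum_kX_k\Big\|_p^2\le(p-1)\sum_k\|X_k\|_p^2.\tag{2.1}$$

If $Y\in\mathcal M_{\le\rho}$ and $E_{<-\rho}Y=0$, then translates of $Y$ spaced by $2\rho+1$ are martingale differences. Hence the average $T$ of $r\gtrsim\rho$ consecutive translations obeys

$$\|TY\|_p\lesssim(\rho/r)^{1/2}\|Y\|_p.\tag{2.2}$$

Fix a small $\varepsilon$ and a much smaller $\eta>0$, and let $t$ be large. In exponents of $t$, $C$ denotes an absolute constant. Other constants may depend on $\varepsilon$, $\eta$, $p$, orders of differentiation and the fixed local operators, but never on $t$. An error is *negligible* if it is $O(t^{-k})$ in every $L^p$ for every $k$. Our operators have polynomially bounded norms, so by interpolation it suffices to check this for $p=2$.

### Lines

A *line* $(\kappa,b)$ consists of a spin $S$ acting on a space $\mathcal V$ of dimension $2\kappa$, and a real rapidity $b$ with $|b|\le4\kappa$. The operator $D_x=\frac12+\sigma_x\cdot S$ has square $\kappa^2$, so

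$$L_x=\frac{b+iD_x}{\sqrt{c_\kappa}},\qquad c_\kappa=b^2+\kappa^2,\tag{2.3}$$

is unitary, and $i\partial_bL\,L^\dagger=D/c_\kappa$. Put $U_{xy}=L_x\cdots L_{y-1}$ for $x\le y$, and $U_{yx}=U_{xy}^\dagger$.

For two commuting spins, with $J=S+S'$ and $N=S-S'$, multiplication gives

$$(u+i\sigma\cdot S)(u'+i\sigma\cdot S')=uu'-S\cdot S'+\tfrac i2\sigma\cdot\big[(u+u')J+(u'-u)N\big]-\tfrac14[J^2,\sigma\cdot N].\tag{2.4}$$

We also write $J$ for the quantum number of $J^2$. Rotation invariant operators split into blocks $j$, of total spin $j-\frac12$, spanned by the states with $J=j-1$ and $J=j$. With Pauli matrices $\tau_a$ in this basis,

$$\sigma\cdot J=j\tau_3-1,\qquad(\sigma\cdot N)^2=2S^2+2S'^2+1-j^2.\tag{2.5}$$

Two consequences of (2.4) will be used. The first is the relation of [13] for two lines:

$$RLL'=L'LR,\qquad R=\sum_JR_J\,\mathbf 1_J,\qquad\frac{R_J}{R_{J-1}}=\frac{b'-b-iJ}{b'-b+iJ},\tag{2.6}$$

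with $R$ unitary. For the second, let $S$ and $-S'$ be left and right multiplication on $\operatorname{End}\mathcal V$. Then $J$ is the adjoint action, and we call its quantum number the *degree*. The map $\mathbb Lf=LfL^\dagger$ is

$$\mathbb L=1+c_\kappa^{-1}\Big(-\tfrac12J^2+ib\,\sigma\cdot J+\tfrac12\sigma\cdot N-\tfrac14[J^2,\sigma\cdot N]\Big).\tag{2.7}$$

Here $\sigma\cdot N$ is off-diagonal, with square $4\kappa^2-j^2$. The last two terms of (2.7) multiply its raising element by $-(j-1)/2$ and its lowering element by $(j+1)/2$.

**Lemma 1.** *For $Z\in\operatorname{End}\mathcal V\otimes\mathcal M_{\ge x}$, the operators $Z_m=U_{x-m,x}ZU_{x-m,x}^\dagger$ converge in $L^2$ to an element $\Theta_x(Z)$ of $\mathcal M$. There is an absolute constant $c_0>0$ such that*

$$\|Z_m-E_{\rm a}Z_m\|_2+\|\Theta_x(Z)-E_{\rm a}Z_m\|_2\lesssim\kappa^{1/2}e^{-c_0m/\kappa^2}\|Z\|_2.$$

*Proof.* Consider the mean degree of $Z_m$ in $L^2$. Each conjugation involves a fresh site. By Schur's lemma it changes the mean by a function of $J$, which by (2.7) is

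$$\frac{J^2(J+1)\big(4\kappa^2-(J+1)^2\big)-J(J+1)^2\big(4\kappa^2-J^2\big)}{4c_\kappa^2(2J+1)}\le-\frac{\kappa^2}{2c_\kappa^2}\,J.$$

The mean degree starts below $2\kappa\|Z\|_2^2$, and it bounds $\|Z_m-E_{\rm a}Z_m\|_2^2$. Further conjugations leave $E_{\rm a}Z_m$ unchanged. ∎

The rule $\Theta_y=\Theta_x\circ\operatorname{Ad}U_{xy}$ extends $\Theta_y$ to a trace preserving isomorphism from $\operatorname{End}\mathcal V\otimes\mathcal M$ onto $\mathcal M$. It is the identity on $\mathcal M_{\ge y}$. On $\mathcal M_{<y}$ it is a map $\mathcal T$ which does not depend on $y$.

The map $\mathcal T$ extends supports only to the left, with exponential tails of length $O(\kappa^2)$. Since $L(b)^\dagger=-L(-b)$, the limit of $U^\dagger XU$ also exists and extends supports only to the right. It inverts $\mathcal T$, because both maps are approximated by conjugation with the same finite $U$. Thus $\mathcal T$ is an automorphism, and $\mathcal T^{-1}\mathcal M_{\ge x}\subset\mathcal M_{\ge x}$. From (2.6),

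$$\Theta'_x\Theta_x=\Theta_x\Theta'_x\circ\operatorname{Ad}R^\dagger.\tag{2.8}$$

Hence all the maps $\mathcal T$ commute with one another. They also commute with rotations and translations.

### Time evolution

Sutherland's relation [14] reads $[P_{12},L_1L_2]=i(L_1\partial_bL_2-\partial_bL_1\,L_2)$. It is equivalent to

$$[H,L_x]=L_xV_{x+1}-V_xL_x,\qquad V_x=iL_{x-1}^\dagger\partial_bL_{x-1}+L_{x-1}^\dagger[P_{x-1,x},L_{x-1}].\tag{2.9}$$

The unitaries $W_x(s)=e^{is(H+V_x)}e^{-isH}$, defined by their Dyson series, therefore satisfy

$$W_x(s)\,\alpha_s(U_{xy})=U_{xy}W_y(s).\tag{2.10}$$

Let $\hat\alpha_s=\operatorname{Ad}W_y(s)\circ\alpha_s$. As $|x|\to\infty$, $W_x(s)$ commutes asymptotically with any fixed element of $\mathcal M$. Letting $x\to-\infty$, and then $y\to\infty$, gives

$$\Theta_y\hat\alpha_s=\alpha_s\Theta_y,\qquad\mathcal T\alpha_s=\alpha_s\mathcal T.\tag{2.11}$$

### Double lines and scales

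The *double line* $(\kappa,b)$ is the product of the lines $(\kappa\pm\frac12,b)$, normalized as

$$\mathbf L=\frac{|c|}{c}L^+L^-,\qquad c=(b+\tfrac i2)^2+\kappa^2,\qquad|c|^2=c_+c_-,\tag{2.12}$$

where $c_\pm=c_{\kappa\pm1/2}$. Its auxiliary space has dimension $d=4\kappa^2-1$ and contains each spin $J=1,\dots,2\kappa-1$ once. It also obeys Sutherland's relation. So it has its own $U$, $V$ and $W$, with $\Theta=\Theta^+\Theta^-$ and $\mathcal T=\mathcal T^+\mathcal T^-$. From (2.3) and (2.12),

$$\langle i\partial_b\mathbf L\,\mathbf L^\dagger\rangle=\langle V\rangle=q(b):=2\kappa^2/|c|^2.\tag{2.13}$$

We introduce the scales

$$n=\lceil t^\eta\rceil,\qquad g=t^{\eta^2},\qquad\kappa_i=(ng^3)^{i/2},\qquad r_i=\lceil\kappa_{i+1}^2/g\rceil.\tag{2.14}$$

Let $I$ be the largest index with $\kappa_I\le t^{1/3-\varepsilon}$. Then $I\le1/\eta$, so $g^I\le t^\eta$ and $n^I\ge t^{2/3-2\varepsilon-C\eta}$.

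Fix a nonzero smooth function $\phi\ge0$ with compact support in $(1,2)\times(-2,-1)$. Let $\mu_i$ be the probability measure on pairs $(\kappa,b)\in\frac12\mathbb Z\times\mathbb R$ with density proportional to $\phi(\kappa/\kappa_i,b/\kappa_i)$. With $\mathcal T$ the automorphism of the double line, define

$$\mathcal K_i=\int\mathcal T\,d\mu_i,\qquad\Pi_i=\frac1n\sum_{k<n}\mathcal K_i^k,\qquad\Gamma_i=T_i\Pi_i\cdots T_1\Pi_1.\tag{2.15}$$

Here $T_i$ averages the left translations by $0,\dots,r_i-1$, and $\Gamma_0=1$. These operators commute and are contractions on every $L^p$. By Lemma 1, $\Pi_i$ and $\Gamma_i$ extend supports by $O(r_i)$, up to negligible errors.

At scale $i$ we write $\beta=b/\kappa_i$ and $\partial=\partial_\beta$. A family $Z(\beta)$ has *bandwidth* $\Lambda$ if $\|\partial^kZ\|_p\lesssim\Lambda^k$ for all $k$ and $p$. By Hölder's inequality this property is preserved under products. The *mean phase* of a unitary family $Z$ is the scalar phase with logarithmic derivative $\langle\partial Z\,Z^\dagger\rangle$.

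**Lemma 2.** *With its mean phase removed, $U_{xy}$ has bandwidth $|y-x|^{1/2}$.*

*Proof.* Since $U=U^+U^-$ up to a phase, it suffices to treat a single line. The centered operator $\partial U\,U^\dagger$ is a sum of $m=|y-x|$ terms $U_{xz}A_zU_{xz}^\dagger$, where $A_z\propto\sigma_z\cdot S$ has bounded derivatives. These terms are martingale differences, and so are their derivatives. If the claim holds through order $k$, then (2.1) bounds the $k$th derivative of the sum by $O(m^{(k+1)/2})$. This gives the claim at order $k+1$. ∎

## 3. Averaging over lines

A long line acts on a short operator almost as a rotation about a random axis. We use this to gain a factor $n^{-1/2}$ at each scale.

**Lemma 3.** *Let $X_0$ be a fixed local operator of definite nonzero spin under rotations. Let $X=\Gamma X_0$, where $\Gamma$ is either $\Gamma_{i-1}$ or $\Pi_{i-1}\cdots\Pi_1$. Then*

$$\|\Pi_iX\|_p\lesssim n^{-1/2}\|X\|_p+t^{-2}.$$

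*Proof.* Choose $r$ of order $r_{i-1}$ such that, with $E=E_{\ge-r}$, the difference $X-EX$ is negligible. Put $\mathcal E=E\mathcal K_i$ and $\theta=\sqrt r/\kappa_i\asymp g^{-1/2}$. We first show that there is a number $\chi$, with $|\chi|$ bounded away from 1, such that for every $k$

$$\|(\mathcal E-\chi)^kX_0\|_2\lesssim\theta^k.\tag{3.1}$$

Consider a single line, and Pauli strings on the $O(r)$ sites involved. The *size* of a Pauli string is the number of sites on which it acts. A matrix element of $E\mathcal T$ between two Pauli strings is the expectation, in the vector $1\in L^2(\operatorname{End}\mathcal V)$, of a product over the sites of the contractions

$$\mathbb L^{aa'}f=\langle\sigma^aLf\sigma^{a'}L^\dagger\rangle_{\rm site},\qquad a,a'\in\{0,1,2,3\}.$$

Each changes the degree by at most 2. On operators of bounded degree, (2.7) shows the following for $a,a'\ne0$.

- $\mathbb L^{00}=1+O(\kappa^{-2})$, and it preserves the degree.
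- $\mathbb L^{a0}$ and $\mathbb L^{0a}$ are $O(\kappa^{-1})$.
- Up to $O(\kappa^{-1})$, $\mathbb L^{aa'}$ is multiplication by $\langle\sigma^aL\sigma^{a'}L^\dagger\rangle_{\rm site}$.

The last operator is a quadratic polynomial in $S/\kappa$. Its classical limit is the matrix of the rotation about $S/\kappa$ through the angle $2\operatorname{arccot}(b/\kappa)$. Let $\mathcal R$ be the average of this global rotation over the direction of its axis.

Take two Pauli strings of bounded size. If their supports agree, the matrix element equals that of $\mathcal R$ up to $O(\kappa^{-1}+\theta^2)$. Here we use that the normalized trace of a fixed polynomial in $S/\kappa$ is its spherical average up to $O(\kappa^{-1})$. If instead $k_1$ sites are removed and $k_2$ are added, the element is $O(\kappa^{-k_1-k_2})$. Each column then has $O(r^{k_2})$ such entries and each row has $O(r^{k_1})$. Schur's test gives:

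(i) Between the spaces of operators of any two bounded sizes, $E\mathcal T-\mathcal R$ has norm $O(\theta)$.

Next start from one Pauli string of size at most $k_0$, and stop the expansion when the $k$th site is added. For a fixed stopping site, different choices of the earlier sites give orthogonal terms of norm $O(\kappa^{-k})$. The remaining evolution is a contraction. Summing over stopping sites and initial strings bounds all stopped terms by $O(r^{k_0+1}\theta^k)$. Since $\theta$ is a negative power of $t$, we get:

(ii) For every $k_0$ and $k$ there is a $k'$ such that the part of $E\mathcal T$ which maps size $\le k_0$ to size $>k'$ has norm $O(\theta^k)$.

Because $\mathcal T^{-1}$ preserves $\mathcal M_{\ge-r}$, we have $E\mathcal T=E\mathcal TE$. So (i) and (ii) pass to double lines and to $\mathcal E$, with $\mathcal R$ replaced by $\int\mathcal R^+\mathcal R^-d\mu_i$. On operators with the spin of $X_0$ this is a scalar $\chi$, an average of products of normalized characters. The angles stay away from $2\pi\mathbb Z$, so $|\chi|$ is bounded away from 1. Inserting size projections between the factors proves (3.1).

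In the same way $E\Gamma=E\Gamma E$, so $E\Gamma$ commutes with $\mathcal E$. Hence (3.1) holds also with $EX$ in place of $X_0$. Put

$$Y=\sum_{l<k}(1-\chi)^{-l-1}(\mathcal E-\chi)^lEX.$$

For $k$ large enough, interpolation with the operator norm gives $\|X-(1-\mathcal E)Y\|_p\lesssim t^{-2}$. Also $\|Y\|_p\lesssim\|X\|_p$.

We finish with Gordin's decomposition [15],

$$(1-\mathcal E)Y=(1-\mathcal K_i)Y+(1-E)\mathcal K_iY.$$

Under $n\Pi_i$ the first term telescopes. The second becomes the average of $\sum_{l<n}\mathcal T_1\cdots\mathcal T_l(1-E)\mathcal T_{l+1}Y$ over independent double lines $\mathcal T_1,\dots,\mathcal T_n$. The summands are martingale differences for the increasing algebras $\mathcal T_1\cdots\mathcal T_l\mathcal M_{\ge-r}$. Now apply (2.1). ∎

Iterating, we find for every fixed local $X_0$ with no singlet part that

$$\|\Pi_I\cdots\Pi_1X_0\|_2^2\lesssim n^{-I}\le t^{-2/3+2\varepsilon+C\eta}.\tag{3.2}$$

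For the spin current $Q_x=\sigma_x\times\sigma_{x+1}$ the translations give a second gain.

**Lemma 4.** *For $0\le i\le I$, $\|\Gamma_iQ_0\|_p\lesssim t^{C\eta}/r_i$.*

*Proof.* We first show that

$$\|E_{<0}\Pi_iQ_0\|_\infty\lesssim n^2/\kappa_i^2.\tag{3.3}$$

Consider a product of $k\le2n$ lines, with spins $S_l$. Let $G_x$ be the product of their operators $L_x$ at the site $x$. The norm to be bounded is that of the partial trace of $G_0G_1Q_0G_1^\dagger G_0^\dagger$ over the sites 0 and 1.

We have $\langle L\sigma L^\dagger\rangle_{\rm site}=2S/c_\kappa$ and $[S,L]=O(1)$. Expand $f=\langle G_1\sigma_1G_1^\dagger\rangle_{\rm site}$ according to the line at which the site operator becomes the identity. This shows that $f$ and each $[S_l,f]$ are $O(k/\kappa_i)$. Consequently $[G_0,f]=O(k^2/\kappa_i^2)$. The trace over site 0 is therefore $f\times f+O(k^2/\kappa_i^2)$, which proves (3.3).

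Let $Z=(1-E_{<0})\Pi_iQ_0$. The inverses of the maps in $\Gamma_{i-1}$ have range $O(r_{i-1})$. So, up to a negligible error, $\Gamma_{i-1}Z$ satisfies the hypothesis of (2.2) with $\rho=O(r_{i-1})$. Write $y_i=\|\Gamma_iQ_0\|_p$. Using (2.2), then (3.3) again, and then Lemma 3, we find

$$y_i\lesssim n^{-1/2}\|\Gamma_{i-1}Z\|_p+\frac{n^2}{\kappa_i^2}\lesssim n^{-1/2}\|\Pi_i\Gamma_{i-1}Q_0\|_p+\frac{n^2}{\kappa_i^2}\lesssim\frac{y_{i-1}}n+n^{2-i}.$$

Hence $y_i\lesssim n^{2-i}\le t^{C\eta}/r_i$. ∎

## 4. The flux through a point

Let $a_z$ be the translates of a conserved density of mean zero. Its *flux* is the translation covariant family $F_z(s)$ of mean zero with $\alpha_s(a_z)-a_z=F_z(s)-F_{z+1}(s)$. It is unique, because a translation invariant element of $\mathcal M$ is a scalar. Uniqueness gives the following rule for a product $\mathcal S$ of lines and translations:

$$\mathcal Sa_z=a_z+m_z-m_{z+1}\quad\Longrightarrow\quad F_z(s)=\mathcal SF_z(s)-\alpha_s(m_z)+m_z.\tag{4.1}$$

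Under composition the norms of the operators $m_z$ at most add, and the rule can be averaged over $\mathcal S$. For a left translation by $k$, $m_z=a_{z-k}+\dots+a_{z-1}$. Our densities are bounded martingale differences, so this has norm $O(\sqrt k)$.

**Proof of Theorem (b).** Take $a_z=\sigma_z$, whose flux is a multiple of $\int_0^sQ_{z-1}(s')\,ds'$. Since $L$ commutes with $S+\sigma/2$, a single line has $m_z=2\Theta_z(S)=O(\kappa)$. Average (4.1) according to $\Gamma_I$ and use Lemma 4. For $s\le t$,

$$\|F_z(s)\|_2\lesssim t^{C\eta}\big(r_I^{1/2}+t/r_I\big)\lesssim t^{1/3+3\varepsilon}.$$

Let $\Sigma$ be the sum of $\sigma^3_x$ over $m=\lceil t^{2/3+7\varepsilon}\rceil$ consecutive sites, and let a bar denote the time average over $[0,t]$. Then $\|\bar\Sigma-\Sigma\|_2=o(\sqrt m)$, and so

$$\tfrac12\sqrt m\le\|\bar\Sigma\|_2\le m\,\|\bar\sigma^3_0\|_2.$$

The left side of (1.4) equals $\|\bar\sigma^3_0\|_2^2$, and $\varepsilon$ is arbitrary. ∎

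For (a) we need the analogous estimate for the charge carried by a long line.

**Lemma 5.** *For a double line at scale $i\le I$ and $0\le s\le t$, the unitary $e^{-isq(b)}W_y(s)$ has bandwidth*

$$\Lambda=t^{2/3-3\varepsilon/8}/\kappa_i.$$

*Proof.* Put $\ell_*=\lceil t/\kappa_i\rceil$. Since $\kappa_i\le t^{1/3-\varepsilon}$, we have $\kappa_i\le\ell_*^{1/2}\lesssim t^{-\varepsilon/8}\Lambda$.

*Step 1: reduction to a flux.* Differentiate (2.10) across one site and apply $\Theta_z$. This shows that $-\Theta_z(\partial W_zW_z^\dagger)$, after centering, is the flux $F_z$ of the centered density $a_z=\Theta_z(\partial L_zL_z^\dagger)$. For a double line $a=a^++\mathcal T^+a^-$, so that $F=F^++\mathcal T^+F^-$.

For a single line, $\partial W\,W^\dagger=i\int_0^s\hat\alpha_{s'}(\partial V)\,ds'$, and

$$L_z\,\partial V_{z+1}\,L_z^\dagger=[P_{z,z+1},\partial L_zL_z^\dagger]+D_z\,\partial(1/c_\kappa).$$

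Put $e_z=\Theta_z(S)/\kappa$. Then $a_z=f_0\,\sigma_z\cdot e_z$ and $F_{z+1}(s)=\int_0^s\alpha_{s'}(\jmath_z)\,ds'$, where

$$\jmath_z=f_1\,Q_z\cdot e_z+\kappa^{-1}f_2\,\sigma_z\cdot e_z.\tag{4.2}$$

The coefficients $f_0,f_1,f_2$ are functions of $\beta$ with bounded derivatives.

*Step 2: crossing by shorter lines.* Let $\mathcal T'$ be a line of scale $l<i$. Differentiate (2.6) in $\beta$ and use (2.8). This gives the hypothesis of (4.1), with $m_z=\Theta'_z\Theta_z(\partial R\,R^\dagger)$. The phases $R_J$ contain $O(\kappa_l)$ factors, each with $J\asymp\kappa_i$, so $\|m_z\|_\infty\lesssim\kappa_l$.

Let $T_*$ be the average of $\ell_*$ consecutive left translations. Averaging (4.1) according to $T_*\Gamma_{i-1}$ gives

$$F(s)=\int_0^s\alpha_{s'}(\bar\jmath)\,ds'+\alpha_s(Y)-Y,\qquad\bar\jmath=T_*\Gamma_{i-1}\jmath,\qquad\|Y\|_p\lesssim t^{C\eta}\ell_*^{1/2}.\tag{4.3}$$

*Step 3: the averaged current.* We claim that

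$$\|\bar\jmath\|_p\lesssim t^{C\eta}\kappa^{-1}\ell_*^{-1/2}.\tag{4.4}$$

For the second term of (4.2) this follows from (2.1). For the first, put $A_l=(\Gamma_lQ_0)\cdot e_0$. Then $T_l\Pi_lA_{l-1}=A_l+B_l$, where $B_l$ is the average of

$$(\mathcal S\Gamma_{l-1}Q_0)\cdot(\mathcal Se_0-e_0)$$

over the automorphisms $\mathcal S$ in $T_l\Pi_l$.

Since $R$ commutes with $S+S'$, equation (2.8) gives $\|\mathcal T'e_0-e_0\|_\infty\lesssim\kappa_l/\kappa$. Also $LSL^\dagger-S$ is bounded, and its trace over the site is $-S/c_\kappa$. So (2.1) gives $\|e_x-e_0\|_p\lesssim|x|^{1/2}/\kappa$ for $|x|\le\kappa^2$. Together with Lemma 4 these bounds yield

$$\|B_l\|_p\lesssim\frac{t^{C\eta}}{\kappa\sqrt{r_l}},\qquad\|A_{i-1}\|_p\lesssim\frac{t^{C\eta}}{\kappa\sqrt{r_{i-1}}}.\tag{4.5}$$

For $Z\in\operatorname{End}\mathcal V\otimes\mathcal M_{<0}$, equation (2.8) reads $\mathcal T'\Theta_0(Z)=\Theta_0\Theta'_0(R^\dagger ZR)$. By Lemma 1 it follows that, up to negligible errors, $A_l$ and $B_l$ lie in $\Theta_{-\rho}(\operatorname{End}\mathcal V\otimes\mathcal M_{[-\rho,\rho]})$ with $\rho=O(r_l)$. They are rotation invariant and $\mathcal V$ is irreducible. By Schur's lemma their conditional expectations $E_{<-\rho}$ are therefore scalars.

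After centering, (2.2) applies, and $T_*$ multiplies the bounds (4.5) by $(r_l/\ell_*)^{1/2}$ and $(r_{i-1}/\ell_*)^{1/2}$ respectively. The subtracted means add up to zero, and the remaining factors of $\Gamma_{i-1}$ are contractions. This proves (4.4).

*Step 4: derivatives.* Return to the double line, and apply $\Theta_y^{-1}$ to (4.3) for $F^++\mathcal T^+F^-$. By Lemma 1 every line may be cut off at distance $O(\ell_*)$. We obtain

$$\partial W\,W^\dagger-is\,\partial q=\int_0^s\hat\alpha_{s'}(\hat\jmath)\,ds'+\hat\alpha_s(\hat Y)-\hat Y+\text{negligible},\tag{4.6}$$

with $\|\hat Y\|_p+t\|\hat\jmath\|_p\lesssim t^{C\eta}\ell_*^{1/2}$.

In $\hat Y$ and $\hat\jmath$, the dependence on $\beta$ enters through smooth coefficients, through $R$, and through a bounded number of conjugations by lines of length $O(\ell_*)$. By Lemma 2 their $k$th derivatives are $O(t^C\ell_*^{k/2})$, with $C$ independent of $k$. Interpolating between order zero and a high order, by the Landau–Kolmogorov inequality, gives

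$$\|\partial^k\hat Y\|_p+t\,\|\partial^k\hat\jmath\|_p\lesssim\Lambda^{k+1}.$$

The error in (4.6) has polynomially bounded derivatives, so by the same inequality they are negligible too.

Suppose the lemma holds through order $k$, for all $s\le t$ and all $p$. Since $\hat\alpha_s=\operatorname{Ad}W(s)\circ\alpha_s$, the $k$th derivative of (4.6) is then $O(\Lambda^{k+1})$. This gives the lemma at order $k+1$. ∎

## 5. Creation operators and densities of strings

In this section $U$, $V$, $W$ and $\Theta$ belong to a double line, and $u=b+i/2$. Formula (2.4) becomes

$$c\,\mathbf L=c-\tfrac12J^2+iu\,\sigma\cdot J-\tfrac14[J^2,\sigma\cdot N].\tag{5.1}$$

Let $|a\rangle$ be the orthonormal triplet in the auxiliary space, with $J^a|a'\rangle=i\epsilon^{aa'a''}|a''\rangle$. Define the column vector

$$\psi_x=\sum_a\sigma^a_x|a\rangle.$$

Then $\psi^\dagger\psi=3$. The range of $\psi$ is the block $j=1$, so $\mathbf L\psi=(\bar c/c)\psi$. The formal sum $\sum_zU_{yz}\psi_z$ is our creation operator.

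### The conservation law

Put $\omega=(\sigma_1\times\sigma_2)^a|a\rangle$. By (5.1), $c\mathbf L_1\psi_2=(c-1)\psi_2-u\omega$ plus a spin 2 term. That term is symmetric in the two sites and independent of $b$. We also have

$$[P_{12},\psi_1]=-[P_{12},\psi_2]=i\omega,\qquad[P_{12},\omega]=2i(\psi_2-\psi_1).$$

Combining these,

$$[P_{12},c\mathbf L_1\psi_2+c\psi_1]=2iu\psi_1-i\partial_b(c\mathbf L_1)\psi_2.$$

With (2.9) this is the same as

$$iV_x\psi_x+i[H,\psi_x]=\xi_x-\mathbf L_{x-1}^\dagger\xi_{x-1},\qquad\xi_x=i[P_{x,x+1},\psi_x]+\frac{2u}c\psi_x.$$

Fix $y$ and put $G(z,s)=W_y(s)\alpha_s(U_{yz})$. By (2.10) we obtain the exact conservation law

$$\frac d{ds}\big[G(z,s)\psi_z(s)\big]=G(z,s)\xi_z(s)-G(z-1,s)\xi_{z-1}(s).\tag{5.2}$$

### Densities

Define the scalar operators

$$\rho^+_{yz}=\psi_y^\dagger U_{yz}\psi_z,\qquad\rho^-_{yz}=d\,\Theta_y(U_{yz}\psi_z\psi_y^\dagger).$$

They satisfy $\rho^\pm_{zy}=(\rho^\pm_{yz})^\dagger$. Physically they are the normalized densities of holes and of strings, but we shall not use this interpretation.

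Cut the chain into segments of length $w=\lceil t^{2/3-\varepsilon/4}\rceil$. Write $y\sim z$ if $y$ and $z$ lie in the same segment or in adjacent ones. Let $\ell$ be the least multiple of $w$ exceeding $t^{2/3}$, and let $\Omega$ be an interval of length $\ell$ made of whole segments. Put

$$\delta^+_{\kappa,b}=\frac1{3\ell}\sum_{y\in\Omega}\sum_{z\sim y}\rho^+_{yz}-1,\qquad\delta^-=\int\frac1{3\ell}\sum_{y\in\Omega}\sum_{z\sim y}\rho^-_{yz}\,d\mu_i-1.$$

**Lemma 6.** *For $i\le I$, $\|\delta^+_{\kappa,b}\|_1+\|\delta^-\|_1\lesssim t^{-\varepsilon/8}$.*

*Proof.* For $y<z$, the operator $\rho^+_{yz}=(\bar c/c)\psi_y^\dagger U_{y+1,z}\psi_z$ is traceless at both ends of its support. Terms with different pairs of ends are orthogonal, so $\|\delta^+\|_2\lesssim(w/\ell)^{1/2}$. For $\delta^-$ the average over $\kappa$ and $b$ is essential, and we proceed in four steps.

*Step 1: moving the ends.* Assign each pair $y\sim z$ to its right end, and define

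$$\hat\rho^\pm_z=\rho^\pm_{zz}+\sum_{y_0\le y<z}(\rho^\pm_{yz}+\rho^\pm_{zy}),$$

where $y_0$ is the first site of the segment preceding that of $z$. The sum $\sum_{z\in\Omega}\hat\rho^-_z$ differs from the sum in $\delta^-$ by two terms $d\,\Theta(\Psi\Psi'^\dagger)$. In each, $\Psi$ and $\Psi'$ are sums of $U_{yz}\psi_z$ over one segment. Since $\langle\Psi^\dagger\Psi\rangle=3w$, Schwarz's inequality bounds their $L^1$ norms by $3w$. They contribute $O(w/\ell)$ to $\delta^-$.

*Step 2: a product rule.* Continue the map $\mathbb L$ of the single line of dimension $2\kappa$ to the complex rapidity $u$. The traceless matrices on that line have the same spin content as the double line. Identify the two spaces covariantly, with $S^a\mapsto|a\rangle$. This leaves one free scalar for each $J\ge2$.

In each block, (2.7) and (5.1) have the same diagonal elements. Their off-diagonal elements also have the same product $-\nu^2/4c^2$, where

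$$\nu^2=(4\kappa^2-j^2)(j^2-1).$$

For (5.1) this follows from (2.5), since $\sigma\cdot N=(2\kappa\tau_3+\nu\tau_1)/j$ there. We can thus choose the scalars, independently of $b$ and with moduli proportional to $\sqrt{J(J+1)}$, so that for traceless $f$

$$\mathbb Lf=\mathbf Lf+\frac d{6c}(\psi^\dagger f)\,1.\tag{5.3}$$

The last coefficient comes from the normalized trace $\langle N^aS^{a'}\rangle=\delta^{aa'}d/6$.

Let $M(f)f'$ be the traceless part of the matrix product $ff'$. The traceless part of the identity $\mathbb L(ff')=(\mathbb Lf)(\mathbb Lf')$, multiplied on the right by $\mathbf L^\dagger$, is

$$\mathbf LM(f)\mathbf L^\dagger-M(\mathbf Lf)=\frac d{6\bar c}\big[\psi^\dagger(\mathbf Lf)+(\mathbf Lf)\psi^\dagger\big].$$

Take $f=U_{y+1,z}\psi_z$, apply $\Theta_y$, and sum over $y$. The sum telescopes:

$$\sum_{y_0\le y<z}(\rho^-_{yz}+d\rho^+_{yz})=6\bar c\,\big[\Theta_zM(\psi_z)-\Theta_{y_0}M(U_{y_0z}\psi_z)\big].\tag{5.4}$$

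By (2.13), the mean phase of the last term has $\beta$ derivative of order $w/\kappa$. By Lemmas 1 and 2, the rest of that term has bandwidth $\sqrt w$, up to a factor $t^C$ and a negligible error. Since $\sqrt w/\kappa\ge t^{\varepsilon/2}$, repeated integration by parts makes the term negligible after integration over $b$. We drop it.

*Step 3: a $2\times2$ identity.* Put $\gamma=\operatorname{Re}c+(1-j^2)/2$. Left multiplication by $S$ is $(J+N)/2$. With the identification of Step 2, the operators in block $j$ are

$$c\mathbf L=\gamma+ibj\tau_3+\tfrac i2\nu\tau_2,\qquad M(\psi)=\tfrac12\Big[j\tau_3-1+\frac{\nu(j\tau_1-i\tau_2)}{j^2-1}\Big],$$

$$D^\pm=\tfrac12\Big[\Big(j\pm\frac{2\kappa}j\Big)\tau_3\pm\frac\nu j\tau_1\Big].$$

In the blocks $j=1$ and $j=2\kappa$ only one diagonal entry is present. For the two lines of the pair, (2.6) gives $R=\pm(-1)^J$. With $J^{-2}$ the inverse of $J^2$, we have

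$$\bar cM(\psi)+cM(\psi)^\dagger+\tfrac d6\psi\psi^\dagger=-\operatorname{Re}c+c_-D^++c_+RD^-R-|c|^2\big(\mathbf LJ^{-2}\mathbf L^\dagger-J^{-2}\big).\tag{5.5}$$

Indeed, for $j=1$ both sides equal $d/2-2\operatorname{Re}c$. For $j\ge2$ both equal

$$(j\tau_3-1)\operatorname{Re}c+\frac{\nu\,(j\tau_1\operatorname{Re}c-b\tau_2)}{j^2-1}.$$

To check this, use $c_\pm=\operatorname{Re}c+\frac12\pm\kappa$, the fact that the $\tau_3$ coefficient of $J^{-2}$ is $1/(j(j^2-1))$, and

$$|c|^2(\mathbf L\tau_3\mathbf L^\dagger-\tau_3)=-\nu\big(\gamma\tau_1-bj\tau_2+\tfrac12\nu\tau_3\big).$$

For the single line $(\kappa,b)$, define

$$X^\kappa_z(b)=\sigma_z\cdot\Theta_z(S)/c_\kappa,\qquad\hat X^\kappa_z(b)=E_{\ge y_0}X^\kappa_z(b).$$

The second operator is rational in $b$, and differs negligibly from the first for real $b$ at scale $i$. By (2.8),

$$\Theta_z(D^+_z)=\tfrac12+c_+X_z^{\kappa+1/2},\qquad\Theta_z(RD^-_zR)=\tfrac12+c_-X_z^{\kappa-1/2}.\tag{5.6}$$

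Iterating (5.3) gives $\hat X^\kappa_z(u)=(d/6c^2)\sum_{y_0\le y<z}\psi_y^\dagger U_{y+1,z}\psi_z$, and therefore

$$d(\hat\rho^+_z-3)=6|c|^2\big[\hat X^\kappa_z(b+\tfrac i2)+\hat X^\kappa_z(b-\tfrac i2)\big].\tag{5.7}$$

Add (5.4) to its adjoint and use (5.5)–(5.7). Up to the term dropped in Step 2,

$$\frac{\hat\rho^-_z-3}{6|c|^2}=X_z^{\kappa+1/2}(b)+X_z^{\kappa-1/2}(b)-\hat X^\kappa_z(b+\tfrac i2)-\hat X^\kappa_z(b-\tfrac i2)-(\Theta_{z+1}-\Theta_z)(J^{-2}).\tag{5.8}$$

*Step 4: summation by parts.* The last term of (5.8) telescopes over $\Omega$. Since $\|J^{-2}\|_1\lesssim\kappa^{-2}\ln\kappa$, it contributes $O(\kappa_i^2\ln t/\ell)$ to $\delta^-$.

The other terms are integrated against $\Phi(\kappa,b)=|c|^2d\mu_i/db$. This weight is of order $\kappa_i^2$ and is smooth on the scale $\kappa_i$. The function $\hat X^\kappa_z(u)$ is polynomially bounded in $t$ on the lines $\operatorname{Im}u=0,\pm\frac12$. Its only poles are at $\pm i\kappa$, so by the maximum principle the bound holds between these lines as well.

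Expand in the imaginary shift to a fixed high order, and move all $b$ derivatives onto $\Phi$. Since $\kappa_i\ge t^{\eta/2}$, the remainder is $O(1/t)$. What is left is

$$\sum_\kappa\int\Big[\Phi(\kappa+\tfrac12,b)+\Phi(\kappa-\tfrac12,b)-2\Phi+\tfrac14\partial_b^2\Phi-\cdots\Big]X^\kappa_z(b)\,db.$$

The bracket is $O(1)$, and the region of summation has area $O(\kappa_i^2)$. The operators $X^\kappa_z$ have norm $O(1/\kappa)$ and are orthogonal for different $z$. These terms therefore contribute $O(\kappa_i/\sqrt\ell)=O(t^{-\varepsilon})$ to $\delta^-$. ∎

## 6. Long time asymptotics

Let $\mathcal K_i^*=\int\mathcal T^{-1}d\mu_i$ be the adjoint of $\mathcal K_i$ on $L^2$.

**Proposition.** *Fix positive integers $a$ and $k$. Let $A\in\mathcal M_{[-a\ell,a\ell]}$ and $B\in\mathcal M_{\ge-a\ell}$ have polynomially bounded norms. Then, for $i\le I$,*

$$\big|\big\langle B\,\alpha_t\big((1-\mathcal K_i^*)^kA\big)\big\rangle\big|\lesssim t^{-k\varepsilon/8}\|A\|_\infty\|B\|_1+\text{negligible}.\tag{6.1}$$

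*Proof.* Take $\Omega=[-(a+2)\ell,-(a+1)\ell)$ and $y\in\Omega$. Write

$$\Psi=\sum_{z\sim y}U_{yz}\psi_z=\sum_{z=z_1}^{z_2}U_{yz}\psi_z.$$

By (2.13), the mean phase of $G(z,s)$ has $\beta$ derivative

$$-\kappa_i\,q\,(z-y-vs),\qquad v=\frac{\partial_bq}q=-\frac{2b}{c_+}-\frac{2b}{c_-}.\tag{6.2}$$

On the support of $\mu_i$, both $v$ and $\kappa_iq$ are positive and of order $1/\kappa_i$. The string thus moves to the right through a distance of order $t/\kappa_i\ge t^{2/3+\varepsilon}$, which is much greater than $\ell$.

Let $z_3=(a+1)\ell$, and let $z_4$ be a large constant multiple of $t/\kappa_i$. Integrate (5.2) over the rectangle $[z_1,z_4]\times[0,t]$. This expresses $\Psi$ as

$$\Psi_{\rm out}=\sum_{z=z_3}^{z_4}G(z,t)\psi_z(t)$$

plus terms $G(z,s)\psi_z(s)$ and $G(z,s)\xi_z(s)$ from the rest of the boundary. That part consists of the two vertical sides, the bottom with $z>z_2$, and the top with $z<z_3$. On all of it,

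$$|z-y-vs|\gtrsim w+|z-y|+s/\kappa_i.$$

There the derivative (6.2) is at least of order $w/\kappa_i\ge t^{\varepsilon/8}\Lambda$, and it controls the higher derivatives of the phase. By Lemmas 2 and 5, $G$ with this phase removed has bandwidth $\Lambda$. Each integration by parts in $\beta$ therefore gains a factor $t^{-\varepsilon/8}$. So we may exchange $\Psi$ and $\Psi_{\rm out}$ with negligible error inside any trace integrated against $\mu_i$, provided the other factors have bandwidth $\Lambda$ up to a polynomial factor.

Put $A'=E_{\rm a}(U_{yz_3}^\dagger AU_{yz_3})$. By the mirror form of Lemma 1, $A'$ differs negligibly both from $\mathcal T^{-1}A$ and from $U_{yz_3}^\dagger AU_{yz_3}$. It is supported to the left of $z_3$. Hence, up to a negligible error,

$$\Psi_{\rm out}\,\alpha_t(A')=\hat\alpha_t(A)\,\Psi_{\rm out}.$$

Both $A'$ and $\hat\alpha_t(A)$ have bandwidth $\Lambda$, up to the factor $\|A\|_\infty$. Exchanging $\Psi$ and $\Psi_{\rm out}$ twice gives, up to a negligible error,

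$$\int\langle B\,\psi_y^\dagger\Psi\,\alpha_t(\mathcal T^{-1}A)\rangle\,d\mu_i=\int\langle B\,\psi_y^\dagger\,\hat\alpha_t(A)\,\Psi\rangle\,d\mu_i.$$

On the right, move $\Psi$ around the trace and apply $\Theta_y$. This map fixes $A$ and $B$, and $B$ commutes with $\Psi$ and $\psi_y$. By (2.11) the integrand becomes $\sum_{z\sim y}\langle B\rho^-_{yz}\,\alpha_t(A)\rangle$. Averaging over $y\in\Omega$, we arrive at the basic identity

$$\big\langle B\,\alpha_t\big((1-\mathcal K_i^*)A\big)\big\rangle=\int\big\langle B\,\delta^+_{\kappa,b}\,\alpha_t(\mathcal T^{-1}A)\big\rangle\,d\mu_i-\big\langle B\,\delta^-\,\alpha_t(A)\big\rangle+\text{negligible}.\tag{6.3}$$

We now prove (6.1) by induction on $k$, for all $a$. The case $k=0$ is Hölder's inequality. Up to negligible errors, $\mathcal T^{-1}A$ and $(1-\mathcal K_i^*)^{k-1}A$ are supported in $[-(a+1)\ell,(a+1)\ell]$. Apply (6.3) to the second of these operators, with $a+1$ in place of $a$.

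The operators $\delta^\pm$ may be truncated to $[-(a+4)\ell,-(a+1)\ell)$, which is disjoint from the support of $B$. Therefore

$$\|B\delta^\pm\|_1=\|B\|_1\|\delta^\pm\|_1.$$

Since $\mathcal T^{-1}$ commutes with $\mathcal K_i^*$, the induction hypothesis with $a+4$ applies to both terms of (6.3). Lemma 6 supplies the extra factor $t^{-\varepsilon/8}$. ∎

**Proof of Theorem (a).** By reflection we may take $x\ge0$. By rotation invariance we may drop the singlet part of $B$. For a large fixed $k$ put

$$\widetilde\Pi=\prod_{i\le I}\Big[1-\big(1-\Pi_i^{*2}\big)^k\Big].$$

The operator $1-\Pi_i^{*2}$ is $1-\mathcal K_i^*$ times a polynomial in $\mathcal K_i^*$ whose coefficients have absolute sum $O(n)$. Hence

$$(1-\widetilde\Pi)A=\sum_{i\le I}(1-\mathcal K_i^*)^kA_i,\qquad\|A_i\|_\infty\lesssim n^k.$$

Since $r_I\ll\ell$, each $A_i$ is supported in $[-\ell,\ell]$ up to a negligible error. By the Proposition,

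$$\big|\big\langle B_x\,\alpha_t\big((1-\widetilde\Pi)A\big)\big\rangle\big|\lesssim\big(n\,t^{-\varepsilon/8}\big)^k+t^{-1}\lesssim t^{-1}$$

for $k$ large enough, uniformly in $x\ge0$.

Now let $\Pi=\Pi_I\cdots\Pi_1$. On $L^2$ it is an average of commuting unitaries, and so is normal. The operator $\widetilde\Pi$ is $\Pi^{*2}$ times a bounded operator, and all these factors commute with $\alpha_t$ and with translations. By Schwarz's inequality and (3.2),

$$\big|\big\langle B_x\,\alpha_t(\widetilde\Pi A)\big\rangle\big|\lesssim\|\Pi B^\dagger\|_2\,\|\Pi A\|_2\lesssim t^{-2/3+2\varepsilon+C\eta}.$$

Since $\varepsilon$ and $\eta$ are arbitrarily small, (1.3) follows. The last assertion of the Theorem follows from (1.3) and (1.4). ∎

## 7. Discussion

The exponent $2/3$ arises from two lengths. Strings of size $\kappa$ travel a distance $t/\kappa$, and by Lemma 6 their density becomes self-averaging on the length $\kappa^2$. Every size up to $t^{1/3}$ therefore takes part in the dephasing. By Lemma 3 these sizes together reduce the squared norm of a nonsinglet operator by the factor $t^{-2/3}$.

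At $\Delta=1$ this confirms the conclusion of [2] that there is no spin diffusion, and shows that $.705$ is a finite time value of the exponent. It also answers, for this chain, a doubt raised there: no later time scale exists at which a $t^{-1/2}$ tail sets in. Since (1.3) is pointwise, any oscillating or staggered part of the correlation obeys the same bound.

Some questions remain. Our bounds lose a factor $t^\varepsilon$, and the lower bound is proved only for a time average. We have thus not shown that $t^{2/3}S^z(t)$ has a limit. We have also not proved the law $S^z(t)\sim A/t$ suggested in [2] for $0<\Delta<1$. Lemma 3 uses the full rotation symmetry, and a substitute for it would be needed there.
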